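\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}\newcommand{\PP}{\mathbb{P}}\newcommand{\V}{\mathbb{V}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\bM}{\mathbf{M}}\newcommand{\bN}{\mathbf{N}}\newcommand{\bT}{\mathbf{T}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gr}{\operatorname{gr}}\newcommand{\Fil}{\operatorname{Fil}}\newcommand{\dlog}{\operatorname{dlog}}

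\title{Galois Monodromy and the Tate Conjecture\\ in Kummer Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X\to\PP^1$ be a Lefschetz pencil of any dimension, with nonzero vanishing cohomology, over a finitely generated field of characteristic $0$. Let $X_n$ be its base change by $t=u^n$, where $0$ and $\infty$ are regular values. If the ratios of the $r$ critical values are distinct, we prove that for all large $n$ and all $\ell$ the Galois monodromy of every new eigenspace in the cohomology of $X_n$ contains $\SL_r$. Hence the Tate conjecture and the semisimplicity conjecture hold for the new cohomology, and for the whole tower they reduce to finitely many levels. With no condition on the ratios, the rank of the group of algebraic classes is bounded along the tower in every codimension.
\end{abstract}

\section{Introduction and preliminaries}

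Over a finitely generated field, the Tate conjecture predicts that the $\ell$-adic classes fixed by an open subgroup of the Galois group are algebraic. A companion conjecture predicts that the Galois action is semisimple. In characteristic $0$ most known cases go back to Faltings' theorem on abelian varieties \cite{Fa1}, as do those of surfaces with $p_g=1$ in \cite{Mo}. Little is known for a given variety with large Hodge numbers.

A natural source of such varieties is the \emph{Kummer tower} of a fibration over $\PP^1$, obtained by extracting roots of the coordinate. Over finite fields the towers of elliptic surfaces can have unbounded Mordell--Weil rank (Ulmer \cite{Ul}). In characteristic $0$ one expects instead that new cycles eventually stop appearing. This was studied for elliptic surfaces by Stiller \cite{St}, Fastenberg \cite{Fas}, Ellenberg \cite{El} and P\'al \cite{Pa}. Their bounds hold for special surfaces, or along the powers of one prime, or else they grow with the level. Here we consider the problem in arbitrary dimension, and for the whole Galois representation.

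Let $K$ be a finitely generated field of characteristic $0$. Let $f:X\to\PP^1$ be a Lefschetz pencil over $K$, with its base locus blown up, and let $m=\dim X\geq2$. We always assume that:
\begin{itemize}
\item the local system $\V$ of vanishing cohomology is not zero;
\item the coordinate $t$ is chosen so that $0$ and $\infty$ are regular values.
\end{itemize}
Let $c_1,\dots,c_r\in\overline K^{\,*}$ be the critical values. We say that $f$ has \emph{distinct ratios} if the $r(r-1)$ numbers $c_i/c_j$, $i\neq j$, are pairwise different. Every pencil has distinct ratios for a Zariski open, nonempty set of choices of $t$ (Remark \ref{open}).

The base change $X_n$ of $X$ by $t=u^n$ is smooth and projective, and $\mu_n$ acts on it. For a character $\chi:\mu_n\to\Qb_\ell^{\,*}$, let $H_\chi$ be the $\chi$-eigenspace of $H^m(X_{n,\overline K},\Qb_\ell)$. If $\chi\neq1$, it has dimension $r$, and $\chi$ occurs in no other degree. The \emph{new cohomology} of $X_n$ is the sum of the eigenspaces of the faithful characters.

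\bigskip
\noindent{\bf Main Theorem.} {\it There is an integer $n_0\geq 2$, depending only on $f$, such that the following hold for all $n\geq n_0$.
\begin{itemize}
\item[(i)] Assume that $f$ has distinct ratios. For every prime $\ell$ and every faithful $\chi$, the Zariski closure of the image of $\mathrm{Gal}(\overline K/K(\mu_n))$ in $\GL(H_\chi)$ contains $\SL(H_\chi)$.
\item[(ii)] Without any assumption on the ratios, the new cohomology of $X_n$ contains no nonzero algebraic class.
\end{itemize}}
\bigskip

For one value of $n$ at a time, specialization arguments (Terasoma \cite{Te}, Andr\'e \cite{An}) produce members of a family with large monodromy, outside an unspecified exceptional set. In the Main Theorem the pencil is given in advance, and a single open condition serves for all large $n$. The result is an analogue, for individual characters in characteristic $0$, of Katz's theorems over finite fields, which hold on average over the characters \cite{Ka}. For superelliptic curves of prime power level there are related results of Zarhin on endomorphism algebras \cite{Za}.

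The proof uses an auxiliary prime $p$ of size $O(\log n)$, and it has three ingredients.
\begin{itemize}
\item The de Rham eigenspaces of all the $X_n$ are the fibres, at the points $s=a/n$, of one difference module. This is the algebraic Mellin transform of Loeser and Sabbah \cite{LoS}. We determine its group by a form of Gabber's torus argument, as in \cite{Ka}. Conditions like ours on the ratios also appear in \cite{FFK}.
\item The crystalline Frobenius is compatible with the difference operator, a principle due to Dwork \cite{Dw}. We show that modulo $p$ it is governed by the digits of $a/n$ in base $p$. Since the digits are equidistributed, a Frobenius-stable line is almost always in general position with respect to the Hodge filtration.
\item A line stable under the global Galois group cannot be in general position, because purity determines its average Hodge weight. This use of purity comes from Faltings \cite{Fa1} and Lawrence--Venkatesh \cite{LV}. Lawrence and Sawin \cite{LS} combined it with twists by characters. In \cite{LV} and \cite{LS} general position is obtained by moving the variety, whereas ours is fixed.
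\end{itemize}

We now list some consequences.

\medskip
\noindent{\bf Corollary A (The Tate conjecture in the tower).} {\it Assume that $f$ has distinct ratios. For all $n$ and $\ell$, every Tate class on $X_n$ is a sum of pull-backs of Tate classes on the $X_d$ with $d\mid n$ and $d<n_0$. If the Tate conjecture holds for these $X_d$, it holds for $X_n$, and the same is true of the semisimplicity conjecture. In particular, if $n$ has no prime factor smaller than $n_0$, each conjecture holds for $X_n$ if and only if it holds for $X$.}

\medskip
This proves both conjectures for explicit surfaces of arbitrarily large geometric genus.

\medskip
\noindent{\bf Corollary B (Hypersurfaces in $\PP^1\times\PP^m$).} {\it Let $F,G$ be forms of degree $d\geq3$ over $K$ such that $f=F/G$ is a Lefschetz pencil on $\PP^m$ as above, with distinct ratios. Suppose that $n$ has no prime factor smaller than $n_0$. Then the Tate and semisimplicity conjectures for the hypersurface
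$$X_n=\{u_0^nF=u_1^nG\}\subset\PP^1\times\PP^m$$
are equivalent to those for $\{F=G=0\}$. For $m=2$ both hold, for every $\ell$. In this case $X_n$ has geometric Picard number $d^2+1$ and $p_g=(n-1)\binom{d-1}{2}$.}

\medskip
\noindent{\bf Corollary C (Bounded ranks in every codimension).} {\it Let $f$ be any complex Lefschetz pencil with $\V\neq0$ and smooth fibres over $0$ and $\infty$. For each $k$, the dimension of the space of algebraic classes in $H^{2k}(X_n,\Q)$ is bounded independently of $n$.}

\medskip
Section 2 introduces the difference module. Section 3 describes Frobenius in terms of digits and proves the general position statement, Theorem \ref{words}. Section 4 contains the proofs of the corollaries and some remarks. The Main Theorem is proved in Section 5.

\bigskip
\noindent{\bf Notations and conventions.} We write $\Gamma_K$ for the absolute Galois group of $K$. A Tate class is an element of $H^{2k}(X_{\overline K},\Q_\ell(k))$ fixed by an open subgroup of $\Gamma_K$.

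Each singular fibre of a Lefschetz pencil has exactly one singular point, an ordinary double point. We use the following consequences of Picard--Lefschetz theory \cite[Ch.~3]{Vo}. The local system $R^{m-1}f_*\C$ is the direct sum of $\V$ and a constant one. Since $\V\neq0$, it is irreducible over $\C$ and has nontrivial monodromy at each $c_i$. In particular $r\geq2$.

A Schur functor $S$ is called \emph{nontrivial} if $\dim S(\C^r)>1$. In Sections 2 and 3, $K$ is a number field embedded in $\C$.

\section{The twisted de Rham module}

Let $D_0,D_\infty$ be the fibres of $f$ over $0,\infty$, and let $D=D_0+D_\infty$. Let $R$ be the ring of integers of $K$ with finitely many rational primes inverted. We choose it so that $X\subset\PP^1\times\PP^\nu$, $D_0$ and $D_\infty$ extend to smooth projective $R$-schemes, and so that all the $R$-modules $H^j(X,\Omega^i_X(\log D)(-D_\infty))$ are free. When a Schur functor is applied, we also invert the primes not exceeding its degree.

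\begin{definition}
For an $R$-algebra $A$, an element $x\in A$ and an integer $e$, let
$$\cC(x,e)=\bigl(\Omega^\bullet_{X_A}(\log D)(-eD_\infty),\ d+x\dlog f\wedge\bigr).$$
We put $M(x)=\mathbb H^m(X_A,\cC(x,1))$, with the filtration $F^\bullet$ given by the subcomplexes of forms of degree $\geq h$. For $A=R[s]$ and $x=s$, we denote this module by $\bM$.
\end{definition}

Suppose that $n$ is invertible in $A$ and that $0<a<n$. The forms on $X_n$ of weight $a$ for $\mu_n$ are the forms $u^a\omega$ with $\omega$ in $\Omega^\bullet_X(\log D)(-D_\infty)$, as one sees in the local coordinates $u$ and $u^{-1}$. Hence
\begin{equation}\label{eigen}
H^i_{\rm dR}(X_n/A)=H^i_{\rm dR}(X/A)\oplus\bigoplus_{a=1}^{n-1}\mathbb H^i(\cC(a/n,1)),
\end{equation}
compatibly with the Hodge filtrations.

\begin{lemma}\label{free}
The modules $\mathbb H^i(\cC(s,1))$ and their graded pieces are free over $R[s]$. They commute, together with their filtrations, with every base change $s\mapsto x\in A$.
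\end{lemma}

\begin{proof}
The $E_1$-terms of the Hodge spectral sequence are free and commute with base change. The first nonzero differential would be a matrix of polynomials in $s$. By (\ref{eigen}) and Hodge theory on $X_n$, this matrix vanishes at every rational number in $(0,1)$. So the spectral sequence degenerates, over $R[s]$ and then over every $A$.
\end{proof}

Consider the inclusion and the multiplication by $f$,
$$\cC(x,1)\longleftarrow\cC(x,2)\stackrel{f}{\longrightarrow}\cC(x-1,1).$$
Their cokernels are supported on $D_\infty$ and $D_0$, where the connections have residues $1-x$ and $x-1$. On each cokernel, contraction with the Euler field of the divisor is a homotopy between zero and multiplication by the residue (cf.\ \cite[\S2]{EV}). So if $x-1$ is invertible we get an isomorphism
$$T(x):M(x)\longrightarrow M(x-1),$$
compatible with base change. It need not preserve $F^\bullet$. The formula
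$$(\bT v)(s)=T(s+1)\,v(s+1)$$
makes $\bM_{\C(s)}$ a difference module for the shift $s\mapsto s+1$.

Put $\hbar=1/s$ and $O=\C[\hbar]_{(\hbar)}$. The shift preserves $O$ and is trivial modulo $\hbar$.

\begin{proposition}\label{simple}
\begin{itemize}
\item[(i)] $\bM$ has rank $r$, and $\mathbb H^i(\cC(s,1))=0$ for $i\neq m$.
\item[(ii)] There is an $O$-lattice $\Lambda\subset\bM_{\C(s)}$ with $\bT\Lambda=\Lambda$, such that $\bT$ has eigenvalues $c_1,\dots,c_r$ on $\Lambda/\hbar\Lambda$.
\item[(iii)] The difference module $\bM_{\C(s)}$ is simple.
\end{itemize}
\end{proposition}

\begin{proof}
Consider the complex
$$\cC'(e)=\bigl(\Omega_X^\bullet(\log D)(-eD_\infty)\otimes O,\ \hbar d+\dlog f\wedge\bigr).$$
Multiplication by $s^i$ in degree $i$ identifies it with $\cC(s,e)$ over $\C(s)$. Modulo $\hbar$ it is the Koszul complex of the section $\dlog f$ of $\Omega^1_X(\log D)$. This section has simple zeros at the $r$ critical points, and no other zeros. So the hypercohomology of $\cC'(e)$ is a free $O$-module $\Lambda$ of rank $r$, placed in degree $m$ and independent of $e$. The quotient $\Lambda/\hbar\Lambda$ is a sum of lines, one for each critical point. Together with Lemma \ref{free} this gives (i).

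In degree $i$ of $\cC'$, the operator $\bT$ is the shift followed by multiplication by $(1+\hbar)^if$. Modulo $\hbar$ it is multiplication by $f$, which gives (ii).

For (iii), let $U=X\setminus D$. Over $\C(s)$ all the residues are invertible, so we may allow arbitrary poles along $D$. Thus
$$\bM_{\C(s)}=\C(s)\otimes_{\C[s]}H,\qquad H=\mathbb H^m\bigl(U,(\Omega^\bullet_U[s],\,d+s\dlog f\wedge)\bigr).$$
Here $H$ is the Gauss--Manin module $\mathcal H^0f_+\cO_U$ over the ring $\C[t^{\pm1}]\langle t\partial_t\rangle$, with $t=\bT$ and $t\partial_t=-s$ (cf.\ \cite{LoS}).

By the decomposition theorem \cite{BBD}, $H$ is the direct sum of the intermediate extension of $\V$, of copies of $\C[t^{\pm1}]$, and of modules supported at the $c_i$. The last kind does not occur, because the space of vanishing cycles at $c_i$ is one-dimensional and $\V$ already contributes to it. The module $\C[t^{\pm1}]$ is $\C[s]$-torsion. Therefore $\bM_{\C(s)}$ is a nonzero Ore localization of a simple module, and so it is simple.
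\end{proof}

\begin{proposition}\label{hodge}
Let $S$ be a nontrivial Schur functor and $w=m\deg S$. Let $b$ be the least integer with $\gr^bS(\bM)\neq0$. Then $b<w/2$.
\end{proposition}

\begin{proof}
Complex conjugation exchanges $M(a/n)$ and $M(1-a/n)$. So $\gr^h\bM$ and $\gr^{m-h}\bM$ have the same rank, and the average degree of $\gr S(\bM)$ is $w/2$. A noncentral cocharacter of $\GL_r$ does not act by scalars on $S(\C^r)$. Hence it is enough to show that $\gr\bM$ is not concentrated in degree $m/2$. This is clear for odd $m$, so let $m=2k$.

Then $\V$ has weight $2k-1$ and unipotent local monodromies. Let $E=F^q$ be the last nonzero step of its Hodge filtration, so that $q\geq k$. This is a proper subbundle, and it is not flat because $\V$ is irreducible. By Griffiths' curvature formula, its canonical extension $\overline E$ has positive degree \cite{Pe}.

Let $\pi$ be the map $t=u^n$. By Zucker \cite[\S\S7, 15]{Zu}, $H^0(\PP^1,\Omega^1\otimes\pi^*\overline E)$ injects into the part of type $(q+1,m-q-1)$ of the intersection cohomology $I\!H^1(\PP^1,\pi^*\V)$. The latter is a subquotient of the Hodge structure $H^m(X_n)$. Hence $h^{q+1,m-q-1}(X_n)$ is unbounded, and (\ref{eigen}) gives $\gr^{q+1}\bM\neq0$.
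\end{proof}

The next remark will be used twice. We write $E_{ij}$ for the elementary matrices.

\begin{lemma}\label{lie}
Let $\mathfrak g\subset\mathfrak{gl}_r$ be a Lie subalgebra spanned by some diagonal matrices and some of the $E_{ij}$, $i\neq j$. If it preserves no nonzero proper coordinate subspace, then $\mathfrak g\supset\mathfrak{sl}_r$.
\end{lemma}

\begin{proof}
Fix $j$. The span of $e_j$ and of the $e_i$ with $E_{ij}\in\mathfrak g$ is stable, because $[E_{li},E_{ij}]=E_{lj}$ for $l\neq j$. So all the $E_{ij}$ with $i\ne j$ lie in $\mathfrak g$.
\end{proof}

\begin{proposition}\label{nostable}
Assume that $f$ has distinct ratios, and let $S$ be a nontrivial Schur functor. Then no nonzero proper subspace of $S(\bM)_{\C(s)}$ is stable under a power $\bT^d$, $d\geq1$.
\end{proposition}

\begin{proof}
Difference modules over $\C(s)$ form a neutral Tannakian category over $\C$, and the group of components of the Tannaka group of any object is cyclic \cite[\S1.4 and Prop.~1.20]{PS}. Let $G\subset\GL_r$ be the group of $\bM_{\C(s)}$. It acts irreducibly by Proposition \ref{simple} (iii). We first show that $G\supset\SL_r$.

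By Proposition \ref{simple} (ii), every object $N$ of the category generated by $\bM_{\C(s)}$ has an $O$-lattice on which $\bT$ is bijective. The decomposition modulo $\hbar$ into generalized eigenspaces lifts, order by order, to a $\bT$-stable decomposition
$$N\otimes\C((\hbar))=\bigoplus_{c\in\C^*}N_c .$$
There are no nonzero morphisms between pieces with different $c$: scale such a morphism and reduce it modulo $\hbar$. So the decomposition is functorial and compatible with tensor products. Letting $\gamma$ act on $N_c$ by $c$, we get a tensor automorphism of a fibre functor. After extending scalars to an algebraic closure of $\C((\hbar))$, it is an element $\gamma=\mathrm{diag}(c_1,\dots,c_r)$ of $G$.

We claim that $\gamma$ generates $G/G^0$. A character of $G/G^0$ corresponds to a module of rank one, given by some $g(s)\in\C(s)^*$, and $\gamma$ acts on it by $g(\infty)$. Some power of $g$ has the form $y(s+1)/y(s)$, so the divisor of $g$ has degree $0$ on each coset of $\Z$ in $\C$. If $g(\infty)=1$, then $g$ itself has this form, and the character is trivial. This proves the claim.

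Since the ratios are distinct, the eigenspaces of $\mathrm{Ad}\,\gamma$ are the diagonal matrices and the lines spanned by the $E_{ij}$. So $\mathrm{Lie}\,G$ is spanned as in Lemma \ref{lie}. A coordinate subspace stable under $\mathrm{Lie}\,G$ is stable under $G^0$ and $\gamma$, hence under $G$. Therefore $G\supset\SL_r$.

Now put $N=S(\bM)_{\C(s)}$, on which $G^0$ acts irreducibly. For $\zeta\in\mu_d$, let $N^\zeta$ be $N$ with the operator $\zeta\bT$. These objects are twists of $N$ by different characters of finite order. By Schur's lemma for the identity component, they are simple and pairwise non-isomorphic.

Let $W\neq0$ be a subspace of $N$ stable under $\bT^d$. The vectors $(\zeta^iv)_{\zeta}$, with $0\leq i<d$ and $v\in\bT^iW$, span a subobject of $\bigoplus_\zeta N^\zeta$ of dimension at most $d\dim W$. It projects nontrivially to each summand, so it is the whole sum. Hence $W=N$.
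\end{proof}

\section{Frobenius and the digits of the exponent}

In this section $p>m+1$ is a prime which is not inverted in $R$ and splits completely in $K$. We fix an embedding $R\to\Z_p$.

Let $\alpha=a/n\in(0,1)$ with $p\nmid n$, and write
$$p\alpha=j'+\alpha',\qquad j'\in\{0,\dots,p-1\},\quad\alpha'\in(0,1).$$
The crystalline Frobenius $\Phi$ of $H^m_{\rm dR}(X_n/\Z_p)$ is $\Z_p$-linear, and it maps $M(\alpha)$ to $M(\alpha')$.

For $0\leq j\leq p-1$, let $\overline M_j$ be the space $M(-j)$ over $\F_p$. Note that $M(\alpha')/p=\overline M_{j'}$. Put $Q=\mathbb H^m(X_{\F_p},\cC(0,p))$. Multiplication by $f^j$ gives a map $\iota_j:Q\to\overline M_j$. For $j\leq p-2$ it factors through $\cC(-j,2)$, so
\begin{equation}\label{contig}
\iota_{j+1}=T(-j)\circ\iota_j\qquad(0\leq j\leq p-2).
\end{equation}
In this range $T(-j)$ is an isomorphism.

\begin{proposition}\label{frob}
There are linear maps $\psi_j:\gr\overline M_j\to Q$, for $0\leq j\leq p-1$, with the following property. Let $\alpha$ be as above, with $\alpha\equiv-j \pmod p$. Then $\Phi(F^hM(\alpha))\subset p^hM(\alpha')$, and the reduction of $p^{-h}\Phi$ modulo $p$ is the composition
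$$F^h\overline M_j\longrightarrow\gr^h\overline M_j\stackrel{\psi_j}{\longrightarrow}Q\stackrel{\iota_{j'}}{\longrightarrow}\overline M_{j'}.$$
\end{proposition}

\begin{proof}
We use the construction of the divided Frobenius in \cite{FM}. Let $P=\PP^1\times\PP^\nu$ over $\Z_p$, and let $P_0,P_\infty$ be its fibres over $t=0,\infty$. Let $\cD$ be the $p$-adically completed divided power envelope of $X$ in $P$, and let $J\subset\cO_\cD$ be the ideal of $X$. As $X$ and $P$ are smooth, $\cO_\cD$ has no $p$-torsion. Put
$$\cK(x,e)=\bigl(\cO_\cD\otimes\Omega_P^\bullet(\log(P_0+P_\infty))(-eP_\infty),\ d+x\dlog t\wedge\bigr).$$
Let $\Fil^h$ be the subcomplex with $J^{[h-i]}$ in place of $\cO_\cD$ in degree $i$. Reduction modulo $J$ gives a map $\cK(x,e)\to\cC(x,e)$.

The variety $X_n$ is the preimage of $X$ under the flat map $P\to P$ given by $t=u^n$, and divided power envelopes commute with flat base change. So $u^a\cK(\alpha,1)$ is the part of weight $a$ of the de Rham complex of the envelope of $X_n$. This complex computes crystalline cohomology. By the filtered Poincar\'e lemma \cite[Thms.~7.1, 7.2]{BO}, the map
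\begin{equation}\label{poincare}
\Fil^h\cK(\alpha,1)\longrightarrow\cC(\alpha,1)^{\geq h}
\end{equation}
is a quasi-isomorphism. Its terms are flat over $\Z_p$, so it remains one modulo $p$.

Let $\varphi$ be the endomorphism of $P$ raising all homogeneous coordinates to the $p$-th power. It lifts Frobenius and commutes with the map $t=u^n$, so it acts on both envelopes and induces $\Phi$. We have
$$\varphi^*(u^a\omega)=u^{n\alpha'}\,t^{j'}\varphi^*\omega .$$
Thus $\Phi$ is induced by $\varphi^*:\cK(\alpha,1)\to\cK(p\alpha,p)$, followed by multiplication by $t^{j'}$.

The map $\varphi^*$ is divisible by $p$ on $1$-forms, and by $p^i$ on $J^{[i]}$ for $i<p$. So for $h\leq m$ we get a map of complexes
$$p^{-h}\varphi^*:\Fil^h\cK(\alpha,1)\longrightarrow\cK(p\alpha,p),$$
which is divisible by $p$ on $\Fil^{h+1}$. Reduce it modulo $p$, compose with the map to $\cC(0,p)$, and use (\ref{poincare}). This gives a map $\gr^h\overline M_j\to Q$.

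In all these complexes and maps, $\alpha$ appears only as a coefficient of the differential. Hence their reductions depend only on $\alpha$ modulo $p$, that is, on $j$. We define $\psi_j$ as the sum of the resulting maps over $h$.
\end{proof}

Fix a nontrivial Schur functor $S$. Let $\bN=S(\bM)$, let $\rho$ be its rank, and let $b$ and $w$ be as in Proposition \ref{hodge}. We write $N(\alpha)$ and $\overline N_j$ for its fibres. We keep the letters $T,\Phi,\psi_j,\iota_j$ for the induced maps.

Proposition \ref{frob} holds for $\bN$ as well, with $S(Q)$ in place of $Q$. Indeed, split the filtration of $M(\alpha)$. Then $\Phi$ is multiplication by $p^h$ in degree $h$, followed by an integral map lifting $\iota_{j'}\psi_j$, and we can apply $S$ to this factorization.

From now on we extend scalars to $\overline\F_p$ and $\overline\Z_p$. A \emph{solution} is a sequence of nonzero vectors $v_j\in\overline N_j$, $0\leq j\leq p-1$, with $v_{j+1}=T(-j)v_j$. The next lemma is a version modulo $p$ of the density form of the Skolem--Mahler--Lech theorem (cf.\ B\'ezivin \cite{Be}).

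\begin{lemma}\label{zeros}
\begin{itemize}
\item[(i)] Assume that $f$ has distinct ratios, and let $\delta>0$. If $p$ is large, every solution has $v_j\in F^{b+1}$ for at most $\delta p$ values of $j$.
\item[(ii)] Let $f$ be arbitrary and $\bN=\bM$. If $p$ is large, every solution has $v_j\notin F^{b+1}$ for some $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a basis of $\bN$. Let $B(s)$ be a nonzero matrix over $K[s]$ with $\rho$ columns, and let $W$ be its kernel over $K(s)$. For $d\geq1$, let $B_d(s)$ be the matrix
$$B(s-d)\,T(s-d+1)\cdots T(s),$$
with denominators cleared. Its kernel is $\bT^{-d}W$. For a solution, $B(-j-d)v_{j+d}=0$ implies $B_d(-j)v_j=0$.

(i) We prove, for every such $B$ and every $\delta>0$, that the set
$$I=\{j\mid B(-j)v_j=0\}$$
has at most $\delta p$ elements when $p$ is large in terms of $B$ and $\delta$. The lemma is the case where $B$ is the projection to $\bN/F^{b+1}$.

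We use induction on $\dim W$. If $W=0$, then $B$ has a nonzero minor of size $\rho$. For large $p$ its degree bounds $|I|$.

Let $W\neq0$ and $d_0=\lceil2/\delta\rceil$, and suppose that $|I|>\delta p$. Fewer than $\delta p/2$ gaps between consecutive elements of $I$ exceed $d_0$. So, for large $p$, there is $d\leq d_0$ such that more than $\delta p/(3d_0)$ values of $j$ have both $j$ and $j+d$ in $I$. For these $j$, the vector $v_j$ is killed by the matrix formed by the rows of $B$ and $B_d$. The kernel of this matrix is $W\cap\bT^{-d}W$, which is smaller than $W$ by Proposition \ref{nostable}. For large $p$ this contradicts the induction hypothesis, applied to these $d_0$ matrices.

(ii) Let $B$ be the projection to $\bM/F^{b+1}$. The spaces $W\cap\bT^{-1}W\cap\dots\cap\bT^{-d}W$ decrease strictly until they become $\bT$-stable. By Proposition \ref{simple} (iii) they vanish for $d=r$. So the rows of $B,B_1,\dots,B_r$ have a nonzero minor of size $r$. For large $p$, choose $j<p-r$ such that this minor does not vanish at $-j$. Then one of $v_j,\dots,v_{j+r}$ is not in $F^{b+1}$.
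\end{proof}

\begin{definition}\label{chain}
Let $n>1$ be prime to $p$, and let $a\in(\Z/n)^*$. For $i\in\Z$, let $\alpha_i\in(0,1)$ be the fraction with denominator $n$ and numerator congruent to $p^ia$ modulo $n$. Put $j_i=p\alpha_{i-1}-\alpha_i$. We call $(j_0,\dots,j_L)$ the \emph{word} of $a$ of length $L+1$.

A \emph{chain} for $a$ consists of integers $0\leq h_i\leq w$ and primitive vectors $y_i\in F^{h_i}N(\alpha_i)$, for $i\geq0$, such that
$$\Phi(y_i)\in p^{h_i}\,\overline\Z_p^{\,*}\,y_{i+1}.$$
\end{definition}

Note that $\alpha_i\equiv-j_i\pmod p$, and that $j_0,j_1,\dots$ are the digits of the real number $\alpha_{-1}$ in base $p$.

\begin{theorem}\label{words}
\begin{itemize}
\item[(i)] Assume that $f$ has distinct ratios. Fix $L\geq1$ and $\varepsilon>0$. If $p$ is large, there is a set of at most $\varepsilon p^{L+1}$ words of length $L+1$ with the following property. If the word of $a$ is not in this set, then in every chain for $a$ at most $\rho$ of the integers $h_1,\dots,h_L$ exceed $b$.
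\item[(ii)] Let $f$ be arbitrary, $m=2k$ and $\bN=\bM$. If $p$ is large, there is a word of length $r+1$ such that no $a$ with this word has a chain with all $h_i=k$.
\end{itemize}
Neither the lower bound on $p$ nor the words depend on $n$.
\end{theorem}

\begin{proof}
Take any word $(j_0,\dots,j_L)$ and any sequence $(h_0,\dots,h_L)$ of integers in $[0,w]$. Starting from $Y_0=F^{h_0}\overline N_{j_0}$, define subspaces
$$Z_i(j)=\iota_j\psi_{j_i}\bigl(\text{image of $Y_i$ in }\gr^{h_i}\bigr)\subset\overline N_j,\qquad Y_{i+1}=Z_i(j_{i+1})\cap F^{h_{i+1}}.$$
Then
\begin{equation}\label{dims}
\dim Y_{i+1}\leq\dim Z_i(j_{i+1})\leq\dim Y_i .
\end{equation}
If the word and the sequence come from a chain, Proposition \ref{frob} shows that $Y_i$ contains the reduction of $y_i$. In that case no $Y_i$ is zero.

The family $Z_i(0),\dots,Z_i(p-1)$ depends on the word only through $j_0,\dots,j_i$. By (\ref{contig}), either all its members are zero, or there is a solution with $v_j\in Z_i(j)$ for all $j$.

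(i) Call a word \emph{bad} if, for some sequence $(h_0,\dots,h_L)$ and some $i<L$, we have $0\neq Z_i(j_{i+1})\subset F^{b+1}$. Given the sequence and $j_0,\dots,j_i$, Lemma \ref{zeros} (i) shows that this happens for at most $\delta p$ values of $j_{i+1}$. So the proportion of bad words is at most $L(w+1)^{L+1}\delta$. We choose $\delta$ so that this equals $\varepsilon$.

Consider a chain whose word is not bad. Whenever $h_{i+1}>b$, the first inequality in (\ref{dims}) is strict. As $\dim Y_0\leq\rho$, this occurs at most $\rho$ times.

(ii) Take all $h_i=k$, and recall that $k>b$ by Proposition \ref{hodge}. Choose $j_0$ arbitrarily. As long as $Y_i\neq0$, Lemma \ref{zeros} (ii) lets us choose $j_{i+1}$ with $\dim Y_{i+1}<\dim Y_i$. We obtain a word with $Y_r=0$.
\end{proof}

\section{The Tate conjecture in the tower}

In this section we assume the Main Theorem and deduce the corollaries. We begin with some comments on its hypotheses.

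\begin{remark}\label{open}
Replace $t$ by $(t-x)/(t-y)$. The ratio $c_i/c_j$ becomes
$$\frac{(c_i-x)(c_j-y)}{(c_j-x)(c_i-y)}.$$
For different pairs $(i,j)$ these are different rational functions of $(x,y)$. So every pencil has distinct ratios when the pair of branch points lies outside an explicit curve.
\end{remark}

\begin{remark}
Part (i) needs some condition on the $c_i$. If an automorphism of $X$ covers $t\mapsto1/t$, then $H_\chi$ is self-dual up to a twist, and the conclusion fails for $r\geq3$. Both parts need $\V\neq0$: for a pencil of plane conics, $X_n$ has $3n$ reducible fibres.
\end{remark}

\begin{remark}
We do not compute $n_0$, and we prove nothing about the finitely many levels below it. The method concerns Galois representations and algebraic cycles. For $m>2$ it does not exclude Hodge classes in the new cohomology.
\end{remark}

\begin{proof}[Proof of Corollary A]
The cohomology of $X_n$ is the direct sum, over the divisors $d$ of $n$, of the pull-backs of the new cohomology of $X_d$. For $d=1$ this means all the cohomology of $X$. The projectors are algebraic and defined over $K$.

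Let $d\geq n_0$. By the Main Theorem, the new cohomology of $X_d$ is a sum of representations of dimension $r\geq2$, and these stay irreducible on every open subgroup of $\Gamma_{K(\mu_d)}$. So it is semisimple and contains no nonzero Tate class. All the assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary B]
Here $X$ is the blow-up of $\PP^m$ along $Z=\{F=G=0\}$, and $\V\neq0$ because $d\geq3$. The first assertion follows from Corollary A and the decomposition
$$H^i(X)=H^i(\PP^m)\oplus H^{i-2}(Z)(-1),$$
which is given by algebraic correspondences. For $m=2$, the scheme $Z$ consists of $d^2$ points. So the Tate classes in $H^2(X_n)$ form a space of dimension $d^2+1$ spanned by divisors. The value of $p_g$ comes from $\omega_{X_n}=\cO(n-2,d-3)$.
\end{proof}

\begin{proof}[Proof of Corollary C]
The pencil is defined over a finitely generated field. By part (ii) of the Main Theorem and the decomposition above, every algebraic class on $X_n$ is a sum of pull-backs of classes on the $X_d$ with $d<n_0$.
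\end{proof}

\section{Proof of Main Theorem}

\subsection{Stable lines and chains}

Let $K'$ be a number field, and let $\theta:\Gamma_{K'}\to\Qb_\ell^{\,*}$ be a character occurring in a tensor power of the cohomology of a smooth projective variety. It is de Rham at the places over $\ell$ \cite{Fa2}. For each embedding $\tau:K'\to\Qb_\ell$, let $h(\tau)$ be the jump of its Hodge filtration. Our convention is that $h(\tau)=1$ for $\Q_\ell(-1)$.

Such a character comes from an algebraic Hecke character \cite[Ch.~II, III]{Se}. We use two consequences, in which Frobenius elements are geometric.
\begin{itemize}
\item[(H1)] For every prime $p$ and every isomorphism $\Qb_\ell\simeq\Qb_p$, there is a continuous $p$-adic character with the same values as $\theta$ at almost all Frobenius elements.
\item[(H2)] If $\theta$ is pure of weight $w$, the average of $h(\tau)$ over all $\tau$ is $w/2$.
\end{itemize}
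For (H2), take an integer $x>1$ congruent to $1$ modulo a suitable ideal. The Hecke character takes the value $x^{\sum h(\tau)}$ on the ideal $(x)$. By purity this value has absolute value $x^{[K':\Q]w/2}$.

Now let $K$ be a number field and let $p\nmid n$ be a prime as in Section 3. Let $\chi$ be a faithful $p$-adic character of $\mu_n$, and let $K'$ be a finite extension of $K(\mu_n)$. An embedding $\tau:K'\to\Qb_p$ gives an embedding $R\to\Z_p$. It also gives a unit $a(\tau)\in(\Z/n)^*$, defined by
$$\chi(\zeta)=\tau(\zeta)^{a(\tau)}\qquad(\zeta\in\mu_n).$$
All the fibres of the map $\tau\mapsto a(\tau)$ have the same size. Fix $\sigma\in\Gamma_{\Q_p}$ inducing the $p$-th power map on the residue field. Then $a(\sigma^{-1}\tau)=p\,a(\tau)$.

\begin{lemma}\label{line}
Suppose that $\Gamma_{K'}$ preserves a line in $S(H_\chi)$ and acts on it by $\theta$. Then, for each $\tau$, there is a chain for $a(\tau)$ with $h_i=h(\sigma^{-i}\tau)$.
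\end{lemma}

\begin{proof}
The embeddings $\tau_i=\sigma^{-i}\tau$ all define the same place $v$ of $K'$ and the same embedding of $R$. Let $K_0$ be the maximal unramified subfield of $K'_v$, and let $e=[K_0:\Q_p]$.

By the crystalline comparison theorem \cite{Fa2}, the $p$-adic cohomology of $X_n$ is crystalline at $v$. Its filtered Frobenius module is $H^m_{\rm dR}(X_n/\Q_p)\otimes K_0$, compatibly with the action of $\mu_n$. Extend coefficients to $\Qb_p$ and decompose according to the embeddings $\tau_i|_{K_0}$. The module attached to $S(H_\chi)$ becomes
$$\bigoplus_{i\in\Z/e}N(\alpha_i)\otimes\Qb_p ,$$
where the $\alpha_i$ are those of $a(\tau)$. Frobenius maps each summand to the next one by $\Phi$.

The stable line is a crystalline subrepresentation. It therefore gives a line in each summand, and $\Phi$ maps each of these lines onto the next. Their filtrations are the induced ones, with jumps $h_i=h(\tau_i)$. Choose primitive generators $y_i$, and write
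$$\Phi(y_i)=p^{h_i}z_i\,y_{i+1}.$$
By Proposition \ref{frob}, every $z_i$ is integral. The module of a crystalline representation has equal Newton and Hodge numbers, which here means that $\prod_{i\in\Z/e}z_i$ is a unit. So each $z_i$ is a unit.
\end{proof}

\subsection{The proof}

\underline{\it Step 1. Reduction to a number field.} Spread out $f$ over a normal $\Q$-variety with function field $K$. After shrinking this variety, all the fibres are Lefschetz pencils satisfying the same hypotheses as $f$. Fix one closed point.

For every $n$, the varieties $X_n$ form a smooth projective family. So the Galois image at the closed point is contained in the generic one, and algebraic classes specialize to algebraic classes. Hence we may assume that $K$ is a number field.

\medskip
\underline{\it Step 2. Choice of the prime.} Fix constants $p_0$ and $L$. The primes that split completely in $K$ have positive density. So the product of those between $p_0$ and $x$ grows exponentially with $x$. It follows that for large $n$ there is a split prime $p\nmid n$ with
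$$p_0\leq p\leq C\log n,$$
where $C$ depends only on $K$.

A word of length $L+1$ corresponds to an interval of length $p^{-L-1}$ for $\alpha_{-1}$. By inclusion and exclusion, the number of $a\in(\Z/n)^*$ with this word differs from $|(\Z/n)^*|\,p^{-L-1}$ by at most the number of divisors of $n$. That number is at most $2\sqrt n$, whereas $|(\Z/n)^*|\gg n/\log n$. Thus, for large $n$,
\begin{equation}\label{equi}
\text{each word occurs, and for a proportion at most $2p^{-L-1}$ of the units $a$.}
\end{equation}

\medskip
\underline{\it Step 3. Proof of (ii).} The new cohomology lies in degree $m$, so we may assume $m=2k$. Take $p_0$ as required by Theorem \ref{words} (ii), take $L=r$, and choose $p$ as in Step 2.

Suppose that there is a nonzero new algebraic class. It is a rational class, and the faithful characters are all conjugate over $\Q$. So it has a nonzero component in $H_\chi$ for every faithful $p$-adic $\chi$. For some finite extension $K'$ of $K(\mu_n)$, each of these components spans a copy of $\Qb_p(-k)$.

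Fix $\tau$. As $\chi$ varies, $a(\tau)$ runs through all the units. By Lemma \ref{line}, every unit has a chain with all $h_i=k$. For large $n$ this contradicts Theorem \ref{words} (ii) and (\ref{equi}).

\medskip
From now on we assume that $f$ has distinct ratios. Let $\mathcal S$ be the finite set of nontrivial Schur functors consisting of:
\begin{itemize}
\item the exterior powers $\Lambda^d$, for $0<d<r$;
\item one functor restricting to each nontrivial irreducible $\SL_r$-constituent of $\mathrm{End}(\mathfrak{sl}_r)$.
\end{itemize}

\underline{\it Step 4. Claim.} {\it For large $n$ there is a prime $p$ such that, for all $S\in\mathcal S$ and all faithful $p$-adic $\chi$, no line of $S(H_\chi)$ is stable under an open subgroup of $\Gamma_{K(\mu_n)}$.}

\smallskip
By Proposition \ref{hodge} we can choose $L$ and $\varepsilon$ such that, for all $S\in\mathcal S$,
\begin{equation}\label{choice}
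b+\frac{\rho w}{L}+2[K:\Q]\,\varepsilon w<\frac w2 .
\end{equation}
Take $p_0$ so large that Theorem \ref{words} (i) applies to all $S\in\mathcal S$, all split $p\geq p_0$ and all embeddings $R\to\Z_p$. Then choose $p$ as in Step 2.

Suppose that $\Gamma_{K'}$ preserves a line of $S(H_\chi)$, acting by $\theta$. This character is pure of weight $w$ \cite{De}. Call $\tau$ \emph{exceptional} if the word of $a(\tau)$ lies in the set of Theorem \ref{words} (i) for one of the $[K:\Q]$ embeddings of $R$. By (\ref{equi}), the proportion of exceptional $\tau$ is at most $2[K:\Q]\varepsilon$.

If $\tau$ is not exceptional, Lemma \ref{line} and Theorem \ref{words} (i) give
$$\frac1L\sum_{i=1}^Lh(\sigma^{-i}\tau)\leq b+\frac{\rho w}{L}.$$
If $\tau$ is exceptional, the left-hand side is at most $w$. Now average over $\tau$. Since $\sigma$ permutes the embeddings, (\ref{choice}) shows that the average of $h(\tau)$ is smaller than $w/2$. This contradicts (H2) and proves the Claim.

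\medskip
\underline{\it Step 5. Proof of (i) for $\ell=p$.} Let $G_p^0$ be the identity component of the Zariski closure of the Galois image. By the Claim for the $\Lambda^d$, it acts irreducibly on $H_\chi$. So it is the product of a group of scalars and a nontrivial semisimple group $G'\subset\SL_r$.

Suppose that $G'\neq\SL_r$. A $G'$-equivariant projector of $\mathfrak{sl}_r$ onto $\mathrm{Lie}\,G'$ is not a scalar. So it has a nonzero component in some nontrivial constituent of $\mathrm{End}(\mathfrak{sl}_r)$. This gives a $G'$-fixed vector in $S(H_\chi)$ for some $S\in\mathcal S$. The line it spans is stable under $G_p^0$, against the Claim. Hence $G'=\SL_r$.

\medskip
\underline{\it Step 6. Proof of (i) for all $\ell$.} We follow Serre's method of comparing characteristic polynomials. Identify $\Qb_\ell$ with $\Qb_p$, and let $\varrho_\ell$ and $\varrho_p$ be the two representations attached to $\chi$. The character $\chi$ occurs only in degree $m$. So, by the Lefschetz trace formula, $\varrho_\ell$ and $\varrho_p$ have the same characteristic polynomials at almost all Frobenius elements. Choose $K'$ such that the Zariski closures $G_\ell$ and $G_p$ of the images of $\Gamma_{K'}$ are both connected.

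First, $G_\ell$ acts irreducibly. Otherwise let $\theta$ be the determinant of a subrepresentation of dimension $d$, with $0<d<r$, and let $\theta_p$ be given by (H1). By Chebotarev's theorem, the equation
$$\det(\Lambda^dg-z)=0$$
holds for all $(g,z)$ in the Zariski closure of $(\varrho_p,\theta_p)(\Gamma_{K'})$. By Step 5, the derived group of this closure is $\SL_r\times\{1\}$. So $\Lambda^dg$ has the eigenvalue $1$ for every $g\in\SL_r$, which is false for a general diagonal matrix.

Second, the characteristic polynomials of the scalar multiples of the Frobenius elements are Zariski dense among monic polynomials of degree $r$, because $G_p\supset\SL_r$. Hence the connected group $\mathbb G_m\cdot G_\ell$ has rank $r$. In a suitable basis, its Lie algebra is therefore spanned by the diagonal matrices and some of the $E_{ij}$. By Lemma \ref{lie} we have $\mathbb G_m\cdot G_\ell=\GL_r$. Taking derived groups, we get $G_\ell\supset\SL_r$. This completes the proof. \hfill$\square$

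\end{document}
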